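\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notations}
\newtheorem{ex}[thm]{Examples}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\Fp{{\mathbb F}_p}
\def\Fq{{\mathbb F}_q}
\def\T{\mathrm T}
\def\GL{\mathrm{GL}}
\def\M{\mathrm M}
\def\Hom{\mathrm{Hom}}
\def\Til{\mathrm{Til}}
\def\V{\mathcal V}
\def\ch{\operatorname{ch}}
\def\Sb{\overline S}
\def\bs{\mathbf s}
\def\bw{\mathbf w}
\def\bl{{\boldsymbol\lambda}}
\def\bt{{\boldsymbol\tau}}

\title[The type of an injective unstable module]{The type of an injective unstable module and support varieties of tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

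\begin{abstract}
The indecomposable summands of the cohomology of elementary abelian $p$-groups are indexed by the simple modules over the matrix semigroups. The type of a summand is the number of times Lannes' $\T$ functor must be applied before a class appears in degree zero. It is also the height of the first Morava K-theory which detects the corresponding stable summand of the classifying space. We give a closed formula for the type of every summand at every prime. More generally, we list the composition factors of the permutation modules $\Fq[V^m]$ for every finite field. The proof rests on a second result: we determine the support variety of every indecomposable tilting module for $\GL_N$, in every characteristic. This proves Cooper's extension to small primes of Humphreys' conjecture in type $A$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Fix a prime $p$ and put $V_n=\Fp^n$. The semigroup $\M_n(\Fp)$ acts on the mod $p$ cohomology $H^*V_n$, and this action commutes with the Steenrod operations. Each projective $\Fp[\M_n(\Fp)]$-module $P$ therefore gives an unstable module
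\[
L_P=\Hom_{\M_n(\Fp)}(P,H^*V_n).
\]
When $P$ ranges over the indecomposable projectives and $n$ varies, one obtains all the indecomposable reduced injective unstable modules \cite{HK88,LS89}.

These modules are labelled by partitions. Let $F_\lambda$ be the simple polynomial functor of highest weight $\lambda$. Call $\lambda$ \emph{restricted} if it does not have $p$ non-empty columns of the same length. The simple right $\M_n(\Fp)$-modules are the $F_\lambda(V_n^*)$, for $\lambda$ restricted with at most $n$ rows. We write $L_\lambda$ for the unstable module attached to the projective cover of $F_\lambda(V_n^*)$. It is the cohomology of a stable summand $X_\lambda$ of $(BV_n)_+$.

Franjou, Nguyen and Schwartz \cite{FHS} proved that Lannes' functor acts on a reduced injective $L$ by
\[
\T L\cong L\oplus (H\otimes\delta L),\qquad H=H^*\Z/p,
\]
where $\delta L$ is again a reduced injective. The operation $\delta$ lowers $n$ by one, and on projective $\GL_n(\Fp)$-modules it is Harish-Chandra restriction. We ask how often $\delta$ must be applied to $L_\lambda$ before a constant summand appears. The question has several classical forms.

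\begin{prop}\label{equiv}
Let $\lambda$ be restricted with at most $n$ rows, and let $m\ge0$. The following conditions are equivalent.
\begin{enumerate}
\item For some $k\le m$, the module $\delta^kL_\lambda$ is non-zero in degree $0$.
\item $F_\lambda(V_n^*)$ is a composition factor of the space of maps $(V_n)^m\to\Fp$.
\item $F_\lambda(V_n^*)$ is a composition factor of $\Fp[x_1,\dots,x_n]/(x_1^{p^m},\dots,x_n^{p^m})$.
\end{enumerate}
For $m\geq1$, they hold if and only if the Morava K-theory $K(m)^*X_\lambda$ is non-zero.
\end{prop}

The last assertion is due to Kuhn \cite{Kuh87}. We call the least such $m$ the \emph{type} of $L_\lambda$.

For $p=2$, the type is the number $\lambda_1$ of columns of $\lambda$; see Carlisle and Kuhn \cite{CK89}, and also \cite{FS90}. At odd primes, the occurrence of $F_\lambda$ in the polynomial algebra has been studied for small $n$ and for special families of partitions \cite{DW92,MW02}. To our knowledge, the type was not known in general.

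\subsection{Main result}
We call the elements of a finite set $B\subset\Z$ \emph{beads}. A \emph{window} is a set of $p$ consecutive integers. Let $c_s(B)$ be the largest number of beads of $B$ that $s$ windows can cover. For a partition $\lambda$ with column lengths $\lambda'_1\ge\lambda'_2\ge\cdots$, and for $N\ge\lambda_1$, put
\[
B_N(\lambda)=\{\lambda'_i-i\mid 1\le i\le N\}.
\]

\begin{thm}\label{type}
Let $\lambda$ be a restricted partition and let $s=\lceil\lambda_1/(p-1)\rceil$. The type of $L_\lambda$ is
\[
ps-c_s\big(B_{(p-1)s}(\lambda)\big).
\]
\end{thm}

In words, the type is the least number of unoccupied sites in $s$ disjoint windows.

\subsection{}
The proof goes through the representations of a second general linear group. Let $K$ be an algebraic closure of $\Fp$. For $B=\{b_1>\dots>b_N\}$, let $\Til(B)$ be the indecomposable tilting module for $\GL_N(K)$ of highest weight $(b_1+1,\dots,b_N+N)$. Every indecomposable tilting module has this form.

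The \emph{support variety} $\V(M)$ of a module $M$ consists of $0$ and of the matrices $x\in\mathfrak{gl}_N$ such that $x^p=0$ and $M$ is not free over $K[x]/(x^p)$. By a theorem of Greene \cite{Gre76}, there is a partition $a(B)$ of $N$, with parts at most $p$, such that
\[
a(B)_1+\dots+a(B)_s=c_s(B)\quad\text{for all }s.
\]

\begin{thm}\label{support}
For all $p$ and $N$, the support variety of $\Til(B)$ is the closure of the nilpotent orbit of Jordan type $a(B)$.
\end{thm}

For $p\ge N$ this statement is Humphreys' conjecture \cite{Hum97} in type $A$. Cooper \cite{Coo10} conjectured it for all $p$, in terms of the conjugate partition, and proved it for $p=2$. Hardesty \cite{Har18} proved it for $p>N+1$. We know of no earlier proof for $2<p<N$. Theorem \ref{type} needs this range, since there $p$ is fixed and $N$ is unbounded.

Like Hardesty, we bound the support from above by passing to a more singular weight and applying Jantzen's theorem on Weyl modules. For small $p$ there are too few integral weights to do this by alcove geometry. We use Kleshchev's branching rule instead, and move one bead at a time.

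Theorem \ref{support} translates into a statement on tensor products. For $1\le u\le p$, let $A_u$ be the direct sum of the $F_\nu$ such that $\nu_1\le u$ and $B_u(\nu)$ lies in a window. Three cases are familiar:
\begin{equation}\label{special}
A_1=\Lambda,\qquad A_{p-1}=\Sb,\qquad A_p=\Lambda^{(1)}.
\end{equation}
Here $\Lambda$ is the exterior algebra, $\Sb$ is the symmetric algebra modulo $p$-th powers, and $(1)$ is the Frobenius twist. For a partition $w$ with parts at most $p$, put $A_w=A_{w_1}\otimes A_{w_2}\otimes\cdots$.

\begin{prop}\label{dictionary}
Let $N=|w|$. The functor $F_\tau$ is a composition factor of $A_w$ if and only if $\tau_1\le N$ and $w\le a(B_N(\tau))$ in the dominance order.
\end{prop}

For $w=((p-1)^m)$, this describes the composition factors of $\Sb^{\otimes m}$ over the algebraic group. These were determined in another form by Donkin and Geranios \cite{DG}. Their case does not suffice here. Over a finite field the factors of Steinberg's tensor product theorem interact, and following this interaction brings in other partitions $w$.

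\subsection{Other finite fields, and examples}
Let $q=p^f$ and $V=\Fq^n$. For a family of partitions $\bl=(\lambda^j)_{j\in\Z/f}$, put $F_\bl=\bigotimes_{j=0}^{f-1}F_{\lambda^j}^{(j)}$. The simple $\Fq[\M_n(\Fq)]$-modules are the $F_\bl(V)$ with each $\lambda^j$ restricted and with at most $n$ rows \cite{Kuh94}.

\begin{thm}\label{allq}
Let $F_\bl(V)$ be such a simple module. Let $(s_j)_{j\in\Z/f}$ be the least family of non-negative integers such that
\[
N_j:=ps_j-s_{j-1}\ \ge\ \lambda^j_1\quad\text{for all }j.
\]
Then $F_\bl(V)$ is a composition factor of the permutation module $\Fq[V^m]$ if and only if
\[
m\ \ge\ ps_j-c_{s_j}\big(B_{N_j}(\lambda^j)\big)\quad\text{for all }j.
\]
\end{thm}

A least family exists, because the set of solutions is non-empty and stable under termwise minimum. The case $m=1$ is classical \cite{BS00}. Restricting to $\GL_n(\Fq)$ gives the composition factors of the permutation representation on $m$-tuples of vectors.

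We return to the prime field. Theorem \ref{type} locates the first occurrence of a simple module in the polynomial algebra up to a factor $n(p-1)$.

\begin{cor}\label{first}
Let $\lambda$ be restricted with $n\geq1$ rows, and let $t$ be the number given by Theorem \ref{type}. The lowest degree $d$ in which $F_\lambda(V_n^*)$ is a composition factor of $\Fp[x_1,\dots,x_n]$ satisfies
\[
\frac{p^t-1}{p-1}\le d\le n(p^t-1).
\]
\end{cor}

We do not determine the exact value of $d$.

\begin{ex}\
\begin{enumerate}
\item For $p=2$ we have $s=\lambda_1$, and $s$ windows cover all $s$ beads. The type is $\lambda_1$.
\item For the Steinberg summand, $\lambda=((p-1)n,\dots,2(p-1),p-1)$. The beads form $n$ blocks of length $p-1$, and the type is $n$.
\item For $p=3$ and $\lambda'=(6,3,3,1)$, the beads are $5,1,0,-3$. Two windows cover at most three of them, so the type is $3$.
\item For $\det^k$ with $1\le k\le p-1$, we have $\lambda=(k^n)$. The beads form blocks of lengths $k$ and $p-1-k$, separated by $n$ empty sites. The type is $\min(n,\,k+1,\,p-k)$.
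\end{enumerate}
\end{ex}

The last example shows the effect of the finite field. By Proposition \ref{dictionary}, the polynomial functor $\Lambda^n$ occurs in $\Sb^{\otimes m}$ only for $m\geq\min(n,p-1)$. Its Frobenius twist already occurs in $\Sb\otimes\Sb$, and the two functors define the same $\M_n(\Fp)$-module.

\begin{nota}
The conjugate of a partition $w$ is $w'$, and $\le$ is the dominance order. We write $x_w$ for a nilpotent matrix of Jordan type $w$, and $\V(B)$ for $\V(\Til(B))$. The \emph{residue} of a bead is its class mod $p$. We picture $\Z$ vertically, with larger integers higher.

A \emph{chain} is a set of beads whose mutual distances are at least $p$. The antichains of the corresponding partial order are the sets of beads lying in a window. Greene's theorem \cite{Gre76} also states that $a(B)'_1+\dots+a(B)'_r$ is the largest size of a union of $r$ chains in $B$.

Windows in a cover may be assumed disjoint: if two overlap, slide the lower one down.
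\end{nota}

\section{Supports of tilting modules, proof of Theorem \ref{support}}

\subsection{Recollections}
We use the following known results.

\smallskip
(a) Tilting modules are determined by their characters. They are stable under duality, tensor products and restriction to Levi subgroups \cite[II.E]{Jan03}. Translating $B$ tensors $\Til(B)$ with a power of the determinant, which does not change $\V(B)$. The dual of $\Til(B)$ is $\Til(-B)$, up to such a power.

\smallskip
(b) Support varieties are closed and stable under conjugation. They satisfy $\V(M^*)=\V(M)$, $\V(M\oplus M')=\V(M)\cup\V(M')$ and $\V(M\otimes M')=\V(M)\cap\V(M')$ \cite{FP86}. In particular, the support of an external tensor product is the product of the supports.

\smallskip
(c) Let $\mu(B)$ be the partition which records how many beads of $B$ have each residue. Jantzen \cite{Jan87} proved, for all $p$, that the support of the Weyl module with the same highest weight as $\Til(B)$ is the closure of the orbit of $x_{\mu(B)'}$. By the linkage principle, all Weyl factors of $\Til(B)$ have the same $\mu$. Hence
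\begin{equation}\label{block}
x_w\in\V(B)\ \Longrightarrow\ \mu(B)\le w'.
\end{equation}

\smallskip
(d) The multiplicity of the Weyl module of highest weight $\nu'$ in $\Til(B_N(\tau))$ equals the multiplicity of $F_\tau$ in the Weyl functor of highest weight $\nu$ \cite{Don93}. With the dual Cauchy formula, this gives
\begin{equation}\label{cauchy}
\prod_{i=1}^n\prod_{j=1}^N(1+v_it_j)=\sum_\tau \ch F_\tau(v_1,\dots,v_n)\cdot\ch\Til(B_N(\tau))(t_1,\dots,t_N).
\end{equation}
The sum is over the partitions with at most $n$ rows and $N$ columns.

\smallskip
(e) The residue of a node of a partition is its column index minus its row index, mod $p$. Let $A$ be a removable node of $\tau$, and consider only nodes with the residue of $A$. Suppose that one can assign, injectively, to each addable node below $A$ a removable node lying between it and $A$. Then, for $n$ large, $F_{\tau\setminus A}(K^{n-1})$ is a composition factor of the restriction of $F_\tau(K^n)$ to $\GL_{n-1}$. This is part of Kleshchev's branching rule \cite{Kle95}; see also \cite{BK00}.

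\begin{lem}\label{split}
\
\begin{enumerate}
\item If $B=B'\sqcup B''$, with all of $B'$ above all of $B''$, then $\V(B)$ contains $\V(B')\times\V(B'')$.
\item For each $s$, there is an $x_w\in\V(B)$ with $w_1+\dots+w_s\ge c_s(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
By highest weights, the restriction of $\Til(B)$ to $\GL_{|B'|}\times\GL_{|B''|}$ has $\Til(B')\boxtimes\Til(B'')$ as a summand, up to determinants. This proves (1).

If $B$ lies in a window, then $\Til(B)$ is a Weyl module whose highest weight is in the lowest alcove. Its dimension is prime to $p$ by Weyl's formula, so $\V(B)$ contains the regular nilpotent matrices. For (2), choose $s$ disjoint windows covering $c_s(B)$ beads. Cut $B$ into the contents of these windows and the remaining single beads, and apply (1).
\end{proof}

\subsection{Moving a bead}
Fix a residue $i$. A \emph{row} is a pair of sites $(z,z+1)$ with $z\equiv i$. Read the rows from top to bottom. In each row, write an opening bracket if $z\in B$, and then a closing bracket if $z+1\in B$. Match the brackets in the usual way.

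A bead of residue $i+1$ is \emph{normal} if its closing bracket is unmatched. A bead of residue $i$ is \emph{conormal} if its opening bracket is unmatched. The site just below a normal bead is empty, so the bead can be \emph{lowered} by one. Likewise, a conormal bead can be \emph{raised} by one. Note that whether a bead is normal depends only on its own row and the rows above it.

\begin{lem}\label{move}
If $B^-$ is obtained from $B$ by lowering a normal bead, or by raising a conormal bead, then $\V(B)\subset\V(B^-)$.
\end{lem}

\begin{proof}
The reflection $z\mapsto-z$ exchanges the two kinds of move. By (a) and (b), it suffices to treat a normal bead.

After a translation, $B=B_N(\tau)$ for a partition $\tau$ with $N$ non-empty columns. A row containing only a closing bracket corresponds to a removable node of $\tau$. A row containing only an opening bracket corresponds to an addable node. All these nodes have the same residue, and higher beads correspond to lower nodes. A row with both brackets is matched within itself. So the normal bead corresponds to a node $A$ as in (e), and $B^-=B_N(\sigma)$ with $\sigma=\tau\setminus A$.

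Compare the coefficients of $v_n^1$ on both sides of \eqref{cauchy}, for $n$ large. This shows that the multiplicity of $\Til(B_N(\tau))$ in $\Til(B_N(\sigma))\otimes K^N$ equals the multiplicity of $F_\sigma(K^{n-1})$ in $F_\tau(K^n)$. The latter is non-zero by (e). Thus $\Til(B)$ is a summand of $\Til(B^-)\otimes K^N$, and (b) applies.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{upper}
If $x_w\in\V(B)$, then $w\le a(B)$.
\end{prop}

\begin{proof}
We must show that $w'_1+\dots+w'_r\geq|Y|$ whenever $Y\subset B$ is a union of $r$ chains. This is clear for $r\geq p$, because the parts of $w$ are at most $p$. So let $1\le r<p$.

Call $\Phi\subset\Z$ a \emph{frame} if every window contains at most $r$ elements of $\Phi$, with equality for all but finitely many windows. The \emph{defect} of $\Phi$ is the sum of $r-|\Phi\cap I|$ over all windows $I$. A frame of defect $0$ is periodic, so it is a union of $r$ residue classes. The set $Y$ lies in a frame: add to it the elements of $r$ residue classes which are far enough above or below it.

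We claim that, given $B$ and a frame $\Phi$ of positive defect, there are a set $B^*$ and a frame $\Phi^*$ of smaller defect such that
\[
\V(B)\subset\V(B^*)\quad\text{and}\quad |B^*\cap\Phi^*|\ge|B\cap\Phi|.
\]
By iteration, we then reach a set $B^{**}$ with $\V(B)\subset\V(B^{**})$ and with at least $|Y|$ beads in $r$ residue classes. The proposition follows from \eqref{block} applied to $B^{**}$.

To prove the claim, let $[z,z+p-1]$ be the highest window containing fewer than $r$ elements of $\Phi$. All higher windows contain exactly $r$ elements. Hence $z+p\in\Phi$, and $\Phi$ is $p$-periodic on $[z+1,\infty)$. Let $b$ be the least integer with $[b,z+p]\subset\Phi$. Since $r<p$, we have $b\ge z+2$. By periodicity,
\[
b+kp\in\Phi\quad\text{and}\quad b-1+kp\notin\Phi\qquad\text{for all }k\ge0.
\]
The window $[b-p,b-1]$ is obtained from $[z,z+p-1]$ by removing elements of $\Phi$ and adding as many other sites. So it too contains fewer than $r$ elements of $\Phi$.

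Define $\Phi^*$ by replacing $b+kp$ with $b-1+kp$, for all $k\ge0$. The window $[b-p,b-1]$ gains one element, and every other window keeps the same number. So $\Phi^*$ is a frame, and its defect is smaller by one.

Define $B^*$ by lowering all normal beads of the form $b+kp$ with $k\geq0$, starting with the lowest. Each is still normal when its turn comes, so $\V(B)\subset\V(B^*)$ by Lemma \ref{move}.

A bead $b+kp$ of $B$ is either lowered into $\Phi^*$, or matched with a bead $b-1+k'p$ with $k'\ge k$. In the second case its partner lies in $\Phi^*\setminus\Phi$, and different beads have different partners. The other beads of $B\cap\Phi$ stay in $B^*\cap\Phi^*$. Hence $|B^*\cap\Phi^*|\ge|B\cap\Phi|$.
\end{proof}

Together with Lemma \ref{split}, this gives
\begin{equation}\label{recover}
c_s(B)=\max\{w_1+\dots+w_s\mid x_w\in\V(B)\}.
\end{equation}
It remains to show that a single $w$ attains all these maxima.

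\subsection{The lower bound}
Lowering the lowest normal bead of residue $i+1$ produces the highest conormal bead of residue $i$, and conversely. These two mutually inverse moves are the usual crystal operators. They generate an equivalence relation on sets of $N$ beads.

By Lemma \ref{move}, equivalent sets have the same support. By \eqref{recover}, they have the same partition $a$. Lowering all the normal beads of one residue gives an equivalent set, and so does raising all the conormal beads of one residue.

Let $h$ be the number of parts of $a(B)$. It is the largest size of a chain in $B$, and in every equivalent set.

\begin{lem}\label{align}
Some set equivalent to $B$ has $h$ beads of the same residue.
\end{lem}

\begin{proof}
Consider all chains $y_1>\dots>y_h$ in all sets equivalent to $B$. Choose one for which the number $t$ of initial terms congruent to $y_1$ is largest. Suppose that $t<h$, and let $d\in[1,p-1]$ be the residue of $y_t-y_{t+1}$. We may assume that $d$ is least among such choices.

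Lower all the normal beads congruent to $y_t$. Each of $y_1,\dots,y_t$ is either lowered, or matched with a bead in its own row or a higher one. So the new set has $t$ beads congruent to $y_t-1$ at heights at least $y_t-1$. The bead $y_{t+1}$ has not moved, and $y_t-1-y_{t+1}\ge p$.

We now repair the rest of the chain. Put $y^*_{t+1}=y_{t+1}$. For $j>t+1$, put $y_j^*=y_j-1$ in the following two cases, and $y^*_j=y_j$ otherwise:
\begin{itemize}
\item $y_j$ was lowered;
\item $y^*_{j-1}=y_{j-1}-1$ and $y_{j-1}-y_j=p$.
\end{itemize}
Successive $y^*_j$ differ by at least $p$.

We check that $y_j^*$ is a bead of the new set. The only case in doubt is the second one, when $y_j$ was not lowered. Then the old set contains beads $y_l,y_l-p,\dots,y_j$ in consecutive rows, where $y_l$ is normal. The partner of $y_j$ lies in a row below that of $y_l$. Each row from there down to that of $y_j$ contains a closing bracket, so any opening bracket in these rows is matched within its own row. Thus the partner of $y_j$ is $y_j-1$, which is therefore a bead.

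We have found a chain of size $h$ in which $d$ is replaced by $d-1$. This contradicts the choice of $d$ if $d>1$, and the choice of $t$ if $d=1$.
\end{proof}

The next argument is modelled on the box--ball system \cite{TS90}, in which clusters of different sizes travel at different speeds.

\begin{lem}\label{drift}
Suppose that the sets equivalent to $B$ have bounded diameter. Then all parts of $a(B)$ are equal.
\end{lem}

\begin{proof}
By Lemma \ref{align} and a translation, we may assume that $B$ has $h$ beads of residue $0$. For $t=0,1,2,\dots$, let step $t$ consist in raising all the conormal beads of residue $t$. We compare the speed of the whole set with the speed of a fullest window.

Suppose that, before step $t$, there are $h$ beads of residue $t$ and $k$ beads of residue $t+1$. At least $h-k$ beads are raised. No more can be, since a residue class is a chain and so contains at most $h$ beads. Thus step $t$ exchanges the numbers of beads of residues $t$ and $t+1$.

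In $p-1$ consecutive steps, the number of beads raised is therefore $(p-1)h-(N-h)=ph-N$. So the mean height of the beads increases by exactly
\begin{equation}\label{speed1}
(ph-N)/N
\end{equation}
every $p-1$ steps.

Put $u=a(B)_1$, and let $Y$ be a set of $u$ beads lying in a window. We update $Y$ at step $t$ as follows.
\begin{enumerate}
\item If no bead of $Y$ is raised, keep $Y$.
\item If $z\in Y$ is raised and $Y$ has no bead of residue $t+1$, replace $z$ by $z+1$. The result lies in a window, because $z+1-p\notin Y$.
\item If $z\in Y$ is raised and $Y$ has a bead of residue $t+1$, that bead is $z+1-p$. Since $z$ is unmatched, $z-p$ is a bead matched with $z+1-p$, and it is not raised. Replace $z$ by $z-p$. The result lies in the window $[z-p,z-1]$.
\end{enumerate}
The sum of the elements of $Y$ increases only in case (2), and then by one.

Consider the $p-u$ residues missing from $Y$. They are unchanged in cases (1) and (3). In case (2), one of them passes from $t+1$ to $t$, and it cannot move again before step $t+p-1$. So case (2) occurs at most $p-u$ times in $p-1$ consecutive steps. The mean height of $Y$ therefore increases by at most
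\begin{equation}\label{speed2}
(p-u)/u
\end{equation}
every $p-1$ steps.

As the diameter is bounded, the two mean heights stay at bounded distance. Hence \eqref{speed1} is at most \eqref{speed2}, that is, $hu\le N$. But $a(B)$ is a partition of $N$ into $h$ parts, each at most $u$. So all its parts equal $u$.
\end{proof}

\subsection{Proof of Theorem \ref{support}}
The closure of the orbit of $x_a$ consists of the nilpotent matrices of Jordan type $w\le a$. By Proposition \ref{upper} and (b), it suffices to show that $x_{a(B)}\in\V(B)$. We use induction on $N$.

Suppose first that some set equivalent to $B$ has two successive beads at distance at least $p$. We may assume that this set is $B$. Cut it between these two beads, into $B'$ and $B''$. No window meets both pieces, so the parts of $a(B)$ are those of $a(B')$ together with those of $a(B'')$. The induction hypothesis and Lemma \ref{split}(1) give $x_{a(B)}\in\V(B)$.

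Otherwise, all sets equivalent to $B$ have diameter less than $Np$. By Lemma \ref{drift}, $a(B)=(u^h)$. Lemma \ref{split}(2), with $s=h$, gives an $x_w\in\V(B)$ where $w$ has at most $h$ parts. Such a partition satisfies $w\ge(u^h)$, so $w=a(B)$ by Proposition \ref{upper}. \qed

\section{Proof of Proposition \ref{dictionary}}

Let $w=(w_1,\dots,w_k)$, and consider the Levi subgroup $L=\prod_i\GL_{w_i}$ of $\GL_N$. Split the variables $t_j$ of \eqref{cauchy} into blocks of sizes $w_i$. The left-hand side is then the product of the corresponding expressions for the blocks.

Comparing coefficients, for $n$ large, gives the following reciprocity, familiar from \cite{Don93,MP99}. Let $\nu^1,\dots,\nu^k$ be partitions with $\nu^i_1\le w_i$. Every composition factor $F_\tau$ of $F_{\nu^1}\otimes\dots\otimes F_{\nu^k}$ has $\tau_1\le N$, and its multiplicity equals that of
\begin{equation}\label{summand}
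\Til(B_{w_1}(\nu^1))\boxtimes\dots\boxtimes\Til(B_{w_k}(\nu^k))
\end{equation}
as a summand of the restriction of $\Til(B_N(\tau))$ to $L$.

Take for $x_w$ a regular nilpotent element of the Lie algebra of $L$. By (b) and Theorem \ref{support} for the groups $\GL_{w_i}$, it lies in the support of \eqref{summand} if and only if each $B_{w_i}(\nu^i)$ lies in a window.

So $F_\tau$ is a composition factor of $A_w$ if and only if $\tau_1\le N$ and $x_w\in\V(B_N(\tau))$. By Theorem \ref{support} for $\GL_N$, the last condition means that $w\le a(B_N(\tau))$. \qed

\section{Composition factors over a finite field}

In this section $q=p^f$, the integer $m$ is fixed, and the index $j$ runs over $\Z/f$. Functors are evaluated on $V=\Fq^n$ and regarded as $\M_n(\Fq)$-modules, so that the $f$-th Frobenius twist is the identity.

The graded algebra of $\Fq[V^m]$, for the powers of its augmentation ideal, is $\Sb(\Fq\otimes_{\Fp}V^m)$. Hence $\Fq[V^m]$ has the same composition factors as
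\begin{equation}\label{graded}
\bigotimes_j\big(\Sb^{\otimes m}\big)^{(j)}.
\end{equation}

\subsection{Inserting $p$ equal columns}

\begin{lem}\label{insert}
Let $\sigma_1\le N$, and let $\tau$ be obtained from $\sigma$ by inserting $p$ columns of the same length, possibly $0$. Then $a(B_{N+p}(\tau))$ is obtained from $a(B_N(\sigma))$ by adding a part equal to $p$.
\end{lem}

\begin{proof}
The set $B_{N+p}(\tau)$ is obtained from $B_N(\sigma)$ by cutting $\Z$ between two sites and inserting a block $J$ of $p$ occupied sites. We show that $c_{s+1}(B_{N+p}(\tau))=c_s(B_N(\sigma))+p$ for all $s\ge0$.

Start with $s$ disjoint windows for $B_N(\sigma)$. If the cut falls inside one of them, that window and $J$ together form two windows. Otherwise, take $J$ as an extra window. This proves one inequality.

Conversely, start with $s+1$ disjoint windows for $B_{N+p}(\tau)$, and delete $J$. If at most one window meets $J$, discard that window, or any window if none does. At most $p$ covered beads are lost. If two windows meet $J$, in $e\le p$ sites altogether, their remaining sites form an interval of length $2p-e$. Shorten it to length $p$. At most $e+(p-e)=p$ covered beads are lost.
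\end{proof}

\subsection{Admissible families}
For a family $\bs=(s_j)$ of non-negative integers, put $N_j=ps_j-s_{j-1}$. A family $\bw=(w^j)$ of partitions with parts at most $p$ is \emph{$\bs$-admissible} if
\[
|w^j|=N_j\quad\text{and}\quad w^j_1+\dots+w^j_{s_j}\ge ps_j-m\qquad\text{for all }j.
\]
These conditions force $s_{j-1}\le m$ for all $j$. Put $A_\bw=\bigotimes_jA_{w^j}^{(j)}$.

We say that a family of partitions $\bt=(\tau^j)$ satisfies $(*)_\bs$ if
\[
\tau^j_1\le N_j\quad\text{and}\quad c_{s_j}\big(B_{N_j}(\tau^j)\big)\ge ps_j-m\qquad\text{for all }j.
\]
By Proposition \ref{dictionary}, this holds if and only if there is an $\bs$-admissible $\bw$ such that, for each $j$, the functor $F_{\tau^j}$ is a composition factor of $A_{w^j}$. One may then take $w^j=a(B_{N_j}(\tau^j))$.

\begin{lem}\label{necessary}
Every composition factor $F_\bl$ of $\Fq[V^m]$, with the $\lambda^j$ restricted, satisfies $(*)_\bs$ for some $\bs$.
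\end{lem}

\begin{proof}
The constant family $w^j=((p-1)^m)$ is admissible for $\bs=(m,\dots,m)$. By \eqref{special} and \eqref{graded}, $F_\bl$ is a composition factor of some $F_\bt$ where $\bt$ satisfies $(*)_\bs$ for some $\bs$. Choose such a $\bt$ with $\sum_j|\tau^j|$ least. It suffices to show that all the $\tau^j$ are restricted, for then $F_\bt$ is simple and $\bt=\bl$.

Suppose that $\tau^j$ is not restricted. Write $\tau^j=\sigma+p\kappa$, with $\sigma$ restricted and $e=\kappa_1\ge1$. By Steinberg's tensor product theorem,
\begin{equation}\label{steinberg}
F_{\tau^j}^{(j)}\cong F_\sigma^{(j)}\otimes F_\kappa^{(j+1)}.
\end{equation}
Since $pe\le N_j\le ps_j$, we have $e\le s_j$. Define $\tilde\bs$ by subtracting $e$ from $s_j$.

Start from the family $w^i=a(B_{N_i}(\tau^i))$. By Lemma \ref{insert}, removing $e$ parts equal to $p$ from $w^j$ gives $a(B_{N_j-pe}(\sigma))$. Make this removal, and then add $e$ parts equal to $1$ to the partition of index $j+1$. The resulting family $\tilde\bw$ is $\tilde\bs$-admissible. This includes the case $f=1$, where both changes affect the same partition.

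The functor $F_\kappa$ is a composition factor of $A_1^{\otimes e}$. Use \eqref{steinberg} and regroup the factors of $F_\bt$ according to their twist. This writes $F_\bt$ as $\bigotimes_iG_i^{(i)}$, where each $G_i$ is a homogeneous polynomial functor whose composition factors all occur in $A_{\tilde w^i}$. The degrees of the $G_i$ add up to $\sum_i|\tau^i|-(p-1)|\kappa|$.

So $F_\bl$ is a composition factor of some $F_{\tilde\bt}$, where $\tilde\bt$ satisfies $(*)_{\tilde\bs}$ and has smaller total size than $\bt$. This contradicts the choice of $\bt$.
\end{proof}

\begin{lem}\label{sufficient}
If $\bw$ is $\bs$-admissible, every composition factor of $A_\bw$ is a composition factor of $\Fq[V^m]$.
\end{lem}

\begin{proof}
Proposition \ref{dictionary} has the following consequence: if $v\le w$, then every composition factor of $A_w$ is a composition factor of $A_v$.

We use descending induction on $\sum_js_j\le fm$. Suppose that all $s_j$ equal $m$. Then each $w^j$ is a partition of $m(p-1)$ with at most $m$ parts, so $w^j\ge((p-1)^m)$. The result follows from \eqref{graded}. If all $N_j$ vanish, then $A_\bw$ is the trivial module and the result is clear.

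In the remaining cases there is a $j$ with $s_j<m$ and $N_{j+1}>0$. Indeed, if $s_j<m$ and $N_{j+1}=0$, then $s_{j+1}=s_j/p<m$. If no suitable $j$ existed, going round $\Z/f$ would show that all $N_j$ vanish.

Let $v$ be obtained from $w^{j+1}$ by subtracting $1$ from its last non-zero part. The sum of the first $s_{j+1}$ parts of $v$ is either the same as for $w^{j+1}$, or equal to
\[
|v|=ps_{j+1}-s_j-1\ge ps_{j+1}-m.
\]
The partition formed by $v$ and an extra part $1$ is dominated by $w^{j+1}$. So the composition factors of $A_{w^{j+1}}$ occur in $A_v\otimes A_1$. Moreover, $A_1^{(j+1)}=A_p^{(j)}$ by \eqref{special}.

Replace $w^{j+1}$ by $v$, and then add a part $p$ to the partition of index $j$. The composition factors of $A_\bw$ occur in $A_{\tilde\bw}$ for this new family $\tilde\bw$. It is admissible for the family obtained from $\bs$ by adding $1$ to $s_j$, so the induction hypothesis applies.
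\end{proof}

\subsection{Proof of Theorem \ref{allq}}
By Lemmas \ref{necessary} and \ref{sufficient}, $F_\bl$ is a composition factor of $\Fq[V^m]$ if and only if $\bl$ satisfies $(*)_{\tilde\bs}$ for some $\tilde\bs$. Let $\bs$ be the least family of the theorem. It remains to show that $(*)_{\tilde\bs}$ implies $(*)_\bs$.

We have $\bs\le\tilde\bs$ termwise. Fix $j$ and put $e=\tilde s_j-s_j$. Then $N_j+pe=p\tilde s_j-s_{j-1}\ge\tilde N_j$. Lemma \ref{insert}, applied to empty columns, gives
\[
c_{s_j}\big(B_{N_j}(\lambda^j)\big)+pe=c_{\tilde s_j}\big(B_{N_j+pe}(\lambda^j)\big)\ge c_{\tilde s_j}\big(B_{\tilde N_j}(\lambda^j)\big)\ge p\tilde s_j-m.
\]
Subtracting $pe$ gives $(*)_\bs$. \qed

\subsection{Proof of Proposition \ref{equiv}, Theorem \ref{type} and Corollary \ref{first}}
Now let $q=p$. The functor $\T$ commutes with tensor products, and $\T H\cong H^{\oplus p}$. By the theorem of \cite{FHS}, $\T^mL_\lambda$ is therefore a direct sum of copies of the modules $H^{\otimes k}\otimes\delta^kL_\lambda$ for $0\le k\le m$, and each of them occurs. So condition (1) of Proposition \ref{equiv} says that $\T^mL_\lambda$ is non-zero in degree $0$.

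By Lannes' computation \cite{Lan92}, the degree $0$ part of $\T^mH^*V_n$ is the space of maps $(V_n)^m\to\Fp$. The degree $0$ part of $\T^mL_P$ is thus the space of $\M_n(\Fp)$-homomorphisms from $P$ to this space. So (1) and (2) are equivalent.

Filtering maps by their polynomial degree shows that the module in (2) has the composition factors of $\Sb(V_n^*)^{\otimes m}$. The algebra in (3) has a filtration with associated graded
\[
\Sb(V_n^*)\otimes\Sb(V_n^*)^{(1)}\otimes\dots\otimes\Sb(V_n^*)^{(m-1)},
\]
and the twists act trivially. So (2) and (3) are equivalent. By \cite{Kuh87}, the rank of $K(m)^*X_\lambda$ is the multiplicity of $F_\lambda(V_n^*)$ in (3). This proves Proposition \ref{equiv}.

In view of \eqref{graded}, Theorem \ref{type} is the case $f=1$ of Theorem \ref{allq}, with $V=V_n^*$. Indeed, the least $s$ with $(p-1)s\ge\lambda_1$ is $\lceil\lambda_1/(p-1)\rceil$.

Finally, the degree $d$ part of the polynomial algebra has the composition factors of the products $\Sb^{d_0}\otimes\Sb^{d_1}\otimes\cdots$ with $\sum_i d_ip^i=d$. If such a product contains $F_\lambda(V_n^*)$, at least $t$ of the $d_i$ are non-zero. Hence $d\ge1+p+\dots+p^{t-1}$. Conversely, $F_\lambda(V_n^*)$ occurs in the algebra in (3) for $m=t$, whose top degree is $n(p^t-1)$. This proves Corollary \ref{first}. \qed

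\end{document}
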